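\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\St}{St}

\title{Subgroups of small index and small simple quotients of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

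\begin{abstract}
For large $n$ we classify the subgroups of the braid group $B_n$ of index at most $(2-\eps)^n$, extending theorems of Artin and Lin that reach index $n$ and $2n$. The level $4$ congruence subgroup shows that the base $2$ is optimal. We also prove that every nonabelian simple quotient of $B_n$ of order at most $\exp(n^{4-\eps})$ comes from the Burau representation over a finite field, and that the smallest one comes from the level $3$ congruence subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $B_n$ be the braid group, with standard generators $\sigma_1,\ldots,\sigma_{n-1}$. For $n\geq3$ it virtually surjects onto a nonabelian free group, so there is no hope of listing all its finite index subgroups or finite quotients. We show that its subgroups of small index and its small simple quotients are nevertheless accounted for by two constructions, which we describe first.

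\subsection*{The standard subgroups}
For $0\leq k<n/2$, let $B_{n,k}\leq B_n$ be the stabilizer of the set of the last $k$ strands. It has index $\binom nk$. There is a surjection
\[
  \Phi_k\colon B_{n,k}\to\ZZ\times(\ZZ^k\rtimes B_k)
\]
that records the exponent sum of the braid formed by the first $n-k$ strands, the total linking number of each of the last $k$ strands with the first $n-k$, and the braid formed by the last $k$ strands. We call a subgroup of $B_n$ \emph{standard} if it is conjugate to $\Phi_k^{-1}(L)$ for some $k<n/2$ and some subgroup $L$.

\subsection*{The congruence subgroups}
The Burau representation $B_n\to\GL_n(\ZZ[t^{\pm1}])$ sends $\sigma_i$ to $I_{i-1}\oplus\begin{psmallmatrix}1-t&1\\t&0\end{psmallmatrix}\oplus I_{n-i-1}$. Setting $t=-1$ and reducing modulo $m$ gives a finite representation, whose kernel is the \emph{level $m$ congruence subgroup} $B_n[m]$. Similarly, for a finite field $\FF$ and $\tau\in\FF^\times$, let $B_n[\FF,\tau]$ be the kernel of the specialization $t=\tau$. Thus $B_n[p]=B_n[\FF_p,-1]$ for $p$ prime.

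Our main theorem is the following.

\begin{maintheorem}\label{main}
For every $0<\eps<1$ there is an $n_0$ such that, for $n\geq n_0$, every subgroup of $B_n$ of index at most $(2-\eps)^n$ is standard.
\end{maintheorem}

The base $2$ cannot be increased: there is a non-standard subgroup of index at most $2^n$ that contains $B_n[4]$ (see Remark~\ref{sharp}).

\begin{maincorollary}\label{maincor}
Suppose $n\geq n_0$ and $N\leq(2-\eps)^n$.
\begin{enumerate}[label=(\alph*)]
\item Conjugacy classes of index $N$ subgroups of $B_n$ correspond bijectively to pairs consisting of an integer $0\leq k<n/2$ and a conjugacy class of subgroups of index $N/\binom nk$ in $\ZZ\times(\ZZ^k\rtimes B_k)$.
\item A primitive action of $B_n$ on $N$ points either has cyclic image or is the action on $k$-element sets of strands for some $k$.
\end{enumerate}
\end{maincorollary}

For example, if $N<\binom n2$, then non-cyclic transitive actions of degree $N$ exist only when $n\mid N$, and their number is the sum of the divisors of $N/n$.

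Theorem~\ref{main} can also be read as a statement about the space of monic squarefree complex polynomials $f$ of degree $n$. Every connected unramified cover of degree at most $(2-\eps)^n$ is dominated by a cover of the following kind. Choose a factorization $f=f_1f_2$ with $\deg f_1<n/2$, pass to a finite cover of the space of polynomials $f_1$, and extract radicals of the discriminant of $f_2$ and of the values of $f_2$ at the roots of $f_1$.

Corollary~\ref{maincor} rules out small alternating quotients of $B_n$. With the classification of finite simple groups, this leads to our second theorem.

\begin{maintheorem}\label{simple}
Let $0<\eps<1$, let $n$ be sufficiently large, and let $\pi\colon B_n\to T$ be a surjection onto a nonabelian finite simple group.
\begin{enumerate}[label=(\alph*)]
\item If $|T|\leq\exp(n^{4-\eps})$, then $\ker\pi$ contains $B_n[\FF,\tau]$ for some $\FF$ and $\tau$.
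\item Let $g=\lfloor(n-1)/2\rfloor$. Then $|T|\geq|\PSp_{2g}(\FF_3)|$. If equality holds, then $T\cong\PSp_{2g}(\FF_3)$ and $\ker\pi$ contains $B_n[3]$.
\end{enumerate}
\end{maintheorem}

A'Campo \cite{AC79} showed that the image of $B_{2g+1}$ in $\Sp_{2g}(\ZZ)$ contains the principal level $2$ subgroup. Hence $B_{2g+1}$ and $B_{2g+2}$ surject onto $\Sp_{2g}(\FF_p)$ for every odd prime $p$, and the bound in (b) is attained.

\subsection*{Related work}
Artin \cite{Art47} classified the transitive actions of $B_n$ on $n$ points. Lin \cite{Lin04} treated all degrees up to $2n$. For $n>8$ he found no further non-cyclic transitive actions below degree $2n$, and exactly three in degree $2n$. In Corollary~\ref{maincor} these are the three index $2$ subgroups of $\ZZ^2$. We know of no earlier classification beyond degree $2n$ that is valid for all large $n$. The analog of Theorem~\ref{main} for symmetric groups is classical, see \cite[Section 5.2]{DM96}.

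Kolay \cite{Kol23} proved that for $m\geq5$ every non-cyclic quotient of $B_m$ has order at least $m!$, and we use this result. For mapping class groups, the subgroups of least index were found by Berrick, Gebhardt and Paris \cite{BGP14}, and the smallest quotients by Kielak and Pierro \cite{KP20}.

Brendle and Margalit \cite{BM18} showed that $B_n[4]$ is generated by the squares of pure braids. Banerjee and Huxford \cite{BH24} found normal generators of $B_n[m]$ for all $m$ when $n\geq5$. Our starting point was the question of where these subgroups sit among all finite index subgroups of $B_n$.

The proof of Theorem~\ref{main} is probabilistic. Its first step is a finite version of an observation of Gohm and K\"ostler \cite{GK09}: braid group actions produce sequences of random variables whose law is unchanged by passing to subsequences. The linear algebra in Section~\ref{linear} follows the approach of Formanek \cite{For96} and Sysoeva \cite{Sys01} to complex representations of dimension at most $n$.

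\begin{remark}\label{sharp}
Let $B_n$ act on $(\ZZ/2\ZZ)^n$, with $\sigma_i$ replacing the coordinates $(y_i,y_{i+1})$ by $(y_{i+1},y_i+1)$. Pure braids act by translations, so $B_n[4]$ acts trivially by \cite{BM18}. The element $\sigma_1^{-1}\sigma_3$ changes $y_1+y_2$, so it has no fixed point. For $n\geq7$ every standard subgroup contains a conjugate of $\sigma_1^{-1}\sigma_3$. Hence the point stabilizers are not standard.
\end{remark}

\begin{remark}
Our proof gives a very large value of $n_0$, and it determines the least index of a non-standard subgroup only up to a factor $2^{o(n)}$. Theorem~\ref{main} and Corollary~\ref{maincor} do not use the classification of finite simple groups.
\end{remark}

\subsection*{Outline of the paper}
Section~\ref{arcs} collects facts about half-twists. Section~\ref{linear} describes the representations of $B_n$ of small dimension, and is needed only for Theorem~\ref{simple}. In Section~\ref{reduction} we derive the main results from Theorem~\ref{majority}, which says that in a small action a majority of the strands are often interchangeable. Section~\ref{final} contains the proof of Theorem~\ref{majority}.

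\section{Background on arcs and half-twists}\label{arcs}

We regard $B_n$ as the mapping class group of a disk with marked points $1,\ldots,n$, placed in cyclic order at the vertices of a convex polygon. An \emph{arc} is an isotopy class of embedded paths joining two distinct marked points and avoiding the others. Disjoint arcs are not allowed to share an endpoint. The half-twist about an arc $a$ is denoted $\sigma_a$. If $a$ and $b$ meet only in one common endpoint, then the braid relation gives
\begin{equation}\label{triangle}
  \sigma_a^{-1}(b)=\sigma_b(a).
\end{equation}

Let $a_{ij}$ be the chord from $i$ to $j$ and let $\sigma_{ij}$ be its half-twist, so that $\sigma_i=\sigma_{i,i+1}$. We choose the direction of the numbering so that $\sigma_i(a_{1,i+1})=a_{1i}$ for $i\geq2$.

For a set $P$ of marked points, let $D_P$ be a small convex neighborhood of its convex hull, and let $B(P)\cong B_{|P|}$ be the group of braids supported in $D_P$. For any fixed $i\in P$, this group is generated by the $\sigma_{ij}$ with $j\in P\setminus\{i\}$. Its conjugacy class in $B_n$ depends only on $|P|$. We abbreviate $B(\{i,\ldots,j\})$ to $B(i,j)$, and write $B(P)'$ for the commutator subgroup.

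\begin{definition}[\textbf{Equivalent arcs}]
Let $x$ be a point of a $B_n$-set. For arcs $a$ and $b$, write $a\sim_xb$ if $\sigma_a^mx=\sigma_b^mx$ for all $m\in\ZZ$.
\end{definition}

This is an equivalence relation, and $a\sim_{hx}b$ if and only if $h^{-1}(a)\sim_xh^{-1}(b)$.

\begin{lemma}\label{classes}
Let $\mathcal A$ be a $\sim_x$-class, and let $\Lambda=\langle\sigma_a:a\in\mathcal A\rangle$. Then every element of $\Lambda$ of exponent sum zero fixes $x$, and $\Lambda$ preserves $\mathcal A$.
\end{lemma}

\begin{proof}
The point $x_m\coloneqq\sigma_a^mx$ does not depend on $a\in\mathcal A$. So every generator of $\Lambda$ sends $x_m$ to $x_{m+1}$, and an element of exponent sum $m$ sends $x$ to $x_m$. For the second claim, apply this to $\sigma_{h(a)}^m=h\sigma_a^mh^{-1}$ with $h\in\Lambda$.
\end{proof}

In particular, if some half-twists generate $B(P)$, then their arcs are all $\sim_x$-equivalent if and only if $B(P)'$ fixes $x$. In that case all arcs in $D_P$ are equivalent.

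Let $\St_P\leq B_n$ be the stabilizer of the set $P$. Let $\Lambda_P$ be the group generated by the half-twists about \emph{all} arcs with both endpoints in $P$, and let $K_P$ be its subgroup of elements of exponent sum zero. Both are normal in $\St_P$.

\begin{definition}[\textbf{Lassos}]
Suppose $1\in P$ and $|P|\geq3$, and let $s\notin P$. The \emph{tether} of $s$ is the part of $a_{1s}$ outside $D_P$. A \emph{lasso about $s$} is an arc with both endpoints in $P$ that leaves $D_P$ exactly once, running out along one side of the tether, around $s$, and back along the other side.
\end{definition}

By the change of coordinates principle, $B(P)$ permutes the lassos about $s$ transitively. Part (a) of the next lemma is of a known type, see for example \cite{QZ19}.

\begin{lemma}\label{lassos}
Suppose $1\in P$ and $|P|\geq3$.
\begin{enumerate}[label=(\alph*)]
\item The group $\Lambda_P$ is generated by $B(P)$ together with the half-twist about one lasso about each $s\notin P$.
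\item If $P=\{1,\ldots,n-k\}$ with $k<n/2$, then $\St_P/\Lambda_P\cong\ZZ^k\rtimes B_k$ and $\ker\Phi_k=K_P$.
\item If $P\cap P'\neq\emptyset$, then $\langle\Lambda_P,\Lambda_{P'}\rangle=\Lambda_{P\cup P'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the kernel of the map on $\St_P$ that forgets the points of $P$. It is the braid group of $P$ in the disk punctured at the other marked points. It acts transitively on arcs with endpoints in $P$, and it is generated by $B(P)$ and the elements $p_s\coloneqq\sigma_{1s}^2$ for $s\notin P$, see \cite{Bel04}.

(a) Let $\Lambda\leq\Lambda_P$ be the subgroup described. It does not depend on the choice of lassos. By transitivity, it suffices to show that each $p_s$ normalizes $\Lambda$.

We can generate $B(P)$ by half-twists about arcs disjoint from $a_{1s}$, together with one about an arc $a$ that meets $a_{1s}$ only at $1$. We can also choose all the lassos disjoint from $a_{1s}$. For the lasso about $s$ itself, let its two ends run along the two sides of $a_{1s}$ and continue to two points of $P\setminus\{1\}$. Then $p_s^{\pm1}$ fixes all these arcs except $a$, which it sends to a lasso about $s$.

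(b) The map $\St_P\to\ZZ^k\rtimes B_k$ kills $\Lambda_P$, and sends the $p_s$ to a basis of $\ZZ^k$. For $s\neq s'$, some $B(P)$-translate of $a_{1s'}$ is disjoint from $a_{1s}$. Hence the generators $p_s$ of $\Pi/\Lambda_P$ commute, and the kernel of the map is exactly $\Lambda_P$. On $\Lambda_P$, the first coordinate of $\Phi_k$ is the exponent sum.

(c) The group $\langle\Lambda_P,\Lambda_{P'}\rangle$ contains a half-twist exchanging any two given points of $P\cup P'$. It is normalized by the pure braid group, which acts transitively on the arcs with given endpoints.
\end{proof}

Thus, for $n\geq5$, a subgroup $H$ is standard if and only if
\begin{equation}\label{sandwich}
  K_P\leq H\leq\St_P\quad\text{for some $P$ with $|P|>n/2$.}
\end{equation}

\section{Representations of small dimension}\label{linear}

In this section, representations are over an algebraically closed field $\Bbbk$ of any characteristic.

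\begin{proposition}\label{burau}
Let $\eps>0$, let $n$ be sufficiently large, and let $V$ be an irreducible representation of $B_n$ with $2\leq\dim V\leq n^{2-\eps}$. Suppose the pure braid group has nonabelian image. Then, after twisting by a character, $V$ is spanned by nonzero vectors $v_1,\ldots,v_{n-1}$ such that, for some $\tau\in\Bbbk^\times$,
\begin{equation}\label{formulas}
  \sigma_iv_{i-1}=v_{i-1}+v_i,\qquad\sigma_iv_i=-\tau v_i,\qquad\sigma_iv_{i+1}=v_{i+1}+\tau v_i,
\end{equation}
and $\sigma_iv_j=v_j$ for $|i-j|\geq2$. Moreover $\dim V\geq n-2$.
\end{proposition}

The vectors $\tau^i(\mathbf e_i-\mathbf e_{i+1})$ in the Burau representation at $t=\tau$ satisfy \eqref{formulas}, so $V$ is a subquotient of that representation.

For a group $A$ acting on $V$, let $[A,V]$ be the span of the vectors $hv-v$ with $h\in A$ and $v\in V$.

\begin{lemma}\label{rank}
There is a constant $C$ with the following property. If $V$ is a $d$-dimensional representation of $B_m$ with $m\geq5$, and $r=\lfloor m/5\rfloor$, then $\dim[B_5',V]\leq Cd\log_2(d)/r$. If $d<r$, then all half-twists act on $V$ by the same operator.
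\end{lemma}

\begin{proof}
The group $A=B_5'$ is perfect and is generated by a finite number $c$ of elements \cite{GL69}. It has $r$ commuting conjugates $A_1,\ldots,A_r$ in $B_m$. Let $w$ be the total dimension of the nontrivial $A$-composition factors of $V$.

A composition factor $U$ of $V$ for $A_1\times\cdots\times A_r$ is a tensor product of irreducible representations of the $A_i$. The nontrivial ones have dimension at least $2$, so there are at most $\log_2\dim U$ of them. Summing over $U$ gives $rw\leq d\log_2d$, and also gives $r\leq d$ if $w>0$. If $w=0$, then the perfect group $A$ acts unipotently, hence trivially. This proves the second claim.

Let $W=[A,V]$. Since $A$ is perfect, $H_0(A;W)=0$. The quantity $\dim H_0-\dim H_1$ is superadditive in short exact sequences. It equals $1$ on the trivial module, and is at least $-c\dim U$ on any module $U$. So $W$ has at most $cw$ trivial composition factors, and $\dim W\leq(c+1)w$.
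\end{proof}

\begin{proof}[Proof of Proposition~\ref{burau}]
Let $d=\dim V$. For an interval $I$ of five or six marked points put $W_I=[B(I)',V]$, and write $W_i$ when $I=\{i,\ldots,i+4\}$. These spaces are nonzero, since $B_n$ has nonabelian image. By Lemma~\ref{rank}, $R\coloneqq\dim W_i$ is both $o(n)$ and $o(d)$.

\emph{Step one: $\sigma_1$ is nearly scalar.}
If $I=\{i,\ldots,i+5\}$, then $B(I)'$ is generated by $B(i,i+4)'$ and $B(i+1,i+5)'$. To see this, apply Lemma~\ref{classes} to the action on the cosets of the subgroup they generate. Hence $W_I=W_i+W_{i+1}$.

By Lemma~\ref{rank}, all half-twists in $B(\{1,\ldots,n\}\setminus I)$ act on $W_I$ by one operator $Z_I$. These operators commute with $B(I)$ and are compatible with inclusions of intervals. In particular, the operators $Z_i$ on the $W_i$ have a common minimal polynomial $f$.

For any polynomial $h$, the subspace $\sum_ih(Z_i)W_i$ is $B_n$-invariant. Indeed, a generator $\sigma_l$ either acts on $W_i$ as $Z_i$, or lies in $B(I)$ for an interval $I\supseteq\{i,\ldots,i+4\}$ of at most six points, and then it preserves $h(Z_I)W_I$. Take $h(z)=f(z)/(z-\lambda)$ for a root $\lambda$ of $f$. The subspace is nonzero, so it is $V$. The operator $\sigma_1-\lambda$ kills the summands with $i\geq3$, so it has rank at most $2R$. After twisting we may assume $\lambda=1$.

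\emph{Step two: disjoint arcs do not interact.}
Put $e_i=\sigma_i-1$. By Lemma~\ref{rank} applied to $e_iV$, the product $e_je_i=e_ie_j$ is the same for all $j$ with $|i-j|\geq2$. It is therefore the same for all such pairs $(i,j)$, and so it commutes with every generator. By Schur's lemma it is a scalar, and its rank is at most $2R<d$, so it vanishes. By conjugation, $(\sigma_a-1)(\sigma_b-1)=0$ for all disjoint arcs $a$ and $b$.

\emph{Step three: $e_1V\cap e_2V=0$.}
Suppose $v\neq0$ lies in this intersection. Then $v$ is fixed by the half-twist about any arc disjoint from $a_{12}$ or from $a_{23}$. Let $P=\{1,\ldots,n\}\setminus\{2\}$. Such arcs include $a_{34},\ldots,a_{n-1,n},a_{n1}$, whose half-twists generate $B(P)$. They also include a lasso about $2$, as in the proof of Lemma~\ref{lassos}. So $\Lambda_P$ fixes $v$.

Since $\St_P/\Lambda_P\cong\ZZ$, the group $\St_P$ has an eigenvector, and hence so does the pure braid group. The pure braid group is normal, so its eigenvectors span $V$. This contradicts the assumption that its image is nonabelian.

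\emph{Step four: the Burau formulas.}
The braid relation reads
\[
  e_1+e_1^2+e_1e_2e_1=e_2+e_2^2+e_2e_1e_2,
\]
and both sides vanish by step three. Hence $e_ie_{i\pm1}=-\sigma_i$ on $e_iV$. Let $v_1\in e_1V$ be an eigenvector of $\sigma_1$, with eigenvalue $-\tau$, and define $v_{i+1}=e_{i+1}v_i$. By induction,
\[
  e_iv_{i+1}=-\sigma_iv_i=\tau v_i,\qquad\sigma_{i+1}v_{i+1}=-e_{i+1}e_iv_{i+1}=-\tau v_{i+1}.
\]
Together with step two this gives the stated formulas, so the $v_i$ are nonzero and span $V$. Finally, $v_1,\ldots,v_{n-2}$ are independent, since $e_{l+1}$ kills $v_1,\ldots,v_{l-1}$ but not $v_l$.
\end{proof}

\section{Reduction of the main theorems to a result on majorities}\label{reduction}

Let $X$ be a nonempty finite $B_n$-set. Probabilities and expectations refer to a uniformly random point $x\in X$, so they are preserved by every braid. Define
\[
  S(x)\coloneqq\{i\in\{3,\ldots,n\}:a_{1i}\sim_xa_{12}\}.
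\]

\begin{theorem}\label{majority}
For every $0<\eps<1$ there is a $\delta>0$ such that, if $n$ is sufficiently large and $|X|\leq(2-\eps)^n$, then
\[
  \Pr\left(|S(x)|\geq(\tfrac12+\delta)n\right)\geq\delta^4.
\]
\end{theorem}

The proof is given in Section~\ref{final}.

\subsection{Proof of Theorem~\ref{main} from Theorem~\ref{majority}}

\begin{proof}
Let $X$ be transitive, with $|X|\leq(2-\eps)^n$. It suffices to find one point whose stabilizer is standard. The idea is that if passing around some strand changed the majority strands, then a single braid would make $S(x)$ very unevenly distributed.

A set $S\subseteq\{3,\ldots,n\}$ is contained in $S(x)$ if and only if $B(\{1,2\}\cup S)'$ fixes $x$. The probability of this depends only on $|S|$. By inclusion--exclusion, the same holds for $\Pr(S(x)=S)$. So, given its size, $S(x)$ is a uniformly random subset of $\{3,\ldots,n\}$.

Let $\ell=\lfloor n/3\rfloor$. For each $s\geq3$, let $I_s$ be one of the intervals $\{s,\ldots,s+\ell\}$ and $\{s-\ell,\ldots,s\}$, chosen to lie in $\{3,\ldots,n\}$. Accordingly, put
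\[
  h_s=\sigma_s\sigma_{s+1}\cdots\sigma_{s+\ell-1}\qquad\text{or}\qquad h_s=\sigma_{s-1}^{-1}\sigma_{s-2}^{-1}\cdots\sigma_{s-\ell}^{-1}.
\]
The braid $h_s$ fixes $a_{1i}$ for $i\notin I_s$. It carries the arcs $a_{1i}$ with $i\in I_s$, in some order, to $a_{1s}$ and the arcs $b_i$ for $i\in I_s\setminus\{s\}$. Here $b_i$ follows $a_{1s}$, passes around $s$ on the outside of the polygon, and then follows $a_{si}$.

Call a subset of $\{3,\ldots,n\}$ \emph{balanced} if its densities in each $I_s$ and in the complement of each $I_s$ are within $\delta/4$ of its overall density. By Hoeffding's inequality for sampling without replacement \cite{Hoe63}, $S(x)$ is unbalanced with probability at most $4ne^{-\delta^2n/32}$. So Theorem~\ref{majority} gives a point $x$ such that $|S(x)|\geq(\frac12+\delta)n$, and such that $S(x)$ and all the sets $S(h_s^{-1}x)$ are balanced.

Let $P=\{1,2\}\cup S(x)$, and let $\mathcal A$ be the $\sim_x$-class of $a_{12}$. It contains all arcs in $D_P$. We claim that it contains a lasso about each $s\notin P$. Suppose not. We have
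\[
  S(h_s^{-1}x)=\{i\geq3:h_s(a_{1i})\in\mathcal A\},
\]
and $b_i$ is a lasso about $s$ for every $i\in S(x)\cap I_s$. Hence $S(h_s^{-1}x)$ has density at most $\frac12-\frac34\delta$ in $I_s$. Outside $I_s$ it agrees with $S(x)$, so there it has density at least $\frac12+\frac34\delta$. This contradicts balance, and proves the claim.

Let $H$ be the stabilizer of $x$. By the claim and Lemmas~\ref{classes} and~\ref{lassos}(a), we have $K_P\leq H$. Enlarge $P$ to a maximal set with this property. If $h\in H$, then also $K_{hP}\leq H$. So the arcs with endpoints in $P$ are all $\sim_x$-equivalent, and so are the arcs with endpoints in $hP$. As $|P\cap hP|\geq2\delta n\geq2$, they lie in the same class. Lemmas~\ref{classes} and~\ref{lassos}(c) give $K_{P\cup hP}\leq H$, so $hP=P$ by maximality. Thus $H$ satisfies \eqref{sandwich}.
\end{proof}

\subsection{Proof of Corollary~\ref{maincor}}

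\begin{proof}
The group $K_P$ induces the alternating group on $P$. So the set $P$ in \eqref{sandwich} is the unique orbit of $H$ on the marked points of size greater than $n/2$. Two standard subgroups with the same $P$ are therefore conjugate in $B_n$ only if they are conjugate in $\St_P$, which gives (a). If $H$ is maximal, then either $H=\St_P$, or $\St_P=B_n$ and $H$ contains $K_P=B_n'$. This gives (b).
\end{proof}

\subsection{Proof of Theorem~\ref{simple}}

\begin{proof}
(a) If $T$ were the alternating group of degree $N$, then $N\leq n^4$, and its natural action would contradict Corollary~\ref{maincor}(b).

By the classification of finite simple groups, $T$ therefore has a nontrivial irreducible projective representation $V$ over some $\overline{\FF}_p$, of dimension $d\leq n^{2-\eps/3}$. For a classical group we take the natural module, and use that $|T|\geq2^{d^2/4}$ for large $d$. For the exceptional and sporadic groups $d$ can be taken bounded. See \cite[Chapter 5]{KL90}.

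Lift the $\pi(\sigma_i)$ to matrices $s_i$, and rescale them in turn so that the relations $s_is_{i+1}s_i=s_{i+1}s_is_{i+1}$ hold. For $|i-j|\geq2$ the commutator $[s_i,s_j]$ is a scalar $\zeta$. All ordered pairs of disjoint arcs lie in one $B_n$-orbit, so $\zeta$ is independent of $(i,j)$, and $\zeta=\zeta^{-1}$. If $\zeta\neq1$, then $s_1,s_3,s_5,\ldots$ anticommute, which forces $d\geq2^{\lfloor n/4\rfloor}$. Hence $\zeta=1$, and $V$ is a linear representation of $B_n$.

The symmetric group $S_n$ has no nonabelian simple quotient, so the pure braid group surjects onto $T$. Proposition~\ref{burau} now shows that $\ker\pi$ contains $B_n[\FF_p(\tau),\tau]$.

(b) Suppose $|T|\leq|\PSp_{2g}(\FF_3)|=3^{n^2/2+O(n)}$. The argument above applies and gives $d\geq n-2$, so $T$ is classical. A linear or unitary group of this dimension has order at least $2^{n^2-O(n)}$, which is too large. So $T$ is symplectic or orthogonal, and $\sigma_1$ preserves a nondegenerate bilinear form on $V$ up to a scalar. By \eqref{formulas} its eigenvalues are $-\tau,1,\ldots,1$, and it follows that $\tau=\pm1$.

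If $\tau=1$, then $V$ factors through $S_n$, which is impossible. So $\tau=-1$ and $p$ is odd. The formulas \eqref{formulas} then define the mod $p$ action of $B_n$ by symplectic transvections, for an alternating form of rank $2g$. Its only irreducible quotient is the quotient by the radical. By A'Campo's theorem $T\cong\PSp_{2g}(\FF_p)$. Hence $p=3$, and $\ker\pi$ contains $B_n[3]$.
\end{proof}

\section{Proof of the result on majorities}\label{final}

We will attach a color to each strand, and use the bound on $|X|$ to show that often more than half of the strands have the same color. We then show that strands of a majority color are interchangeable. The strict majority is essential: in Remark~\ref{sharp} there are two equally likely colors, and no strands are interchangeable.

\begin{proof}[Proof of Theorem~\ref{majority}]
Fix $0<\delta<\frac14$ with
\[
  (2-\eps)^{-1/(1-3\delta)}>\tfrac12+5\delta.
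\]
Throughout, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in $X$. Define the nondecreasing functions
\[
  \alpha(j)\coloneqq\Pr\bigl(\sigma_1x\in B(2,j)x\bigr),\qquad\beta(j)\coloneqq\Pr\bigl(\sigma_1x\in B(3,j)x\bigr).
\]
By the change of coordinates principle, for any arc $a$ and set $P$ we have
\begin{equation}\label{coords}
  \Pr\bigl(\sigma_ax\in B(P)x\bigr)=
  \begin{cases}
    \alpha(|P|+1)&\text{if $a$ crosses $\partial D_P$ exactly once,}\\
    \beta(|P|+2)&\text{if $a$ is disjoint from $D_P$.}
  \end{cases}
\end{equation}

\subsection{Step one: colors}
Let $3\leq j\leq n$ and $G=B(2,j)$. For $1\leq l\leq j$, the \emph{color} of strand $l$ at $x$ is the $G$-orbit
\[
  \chi_l(x)\coloneqq G\sigma_1\sigma_2\cdots\sigma_{l-1}x.
\]
For $i<j$, the braid relations give
\begin{equation}\label{shift}
  \chi_i(\sigma_ix)=\chi_{i+1}(x),\qquad\chi_l(\sigma_ix)=\chi_l(x)\quad\text{if }l\neq i,i+1.
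\end{equation}
Consequently, for fixed $m$, the joint law of $(\chi_{l_1},\ldots,\chi_{l_m})$ is the same for all $l_1<\cdots<l_m$. This remains true after conditioning on the $B(1,j)$-orbit of $x$. In particular, any two strands have the same color with probability $\alpha(j)$.

For $2\leq l\leq j$ put $\gamma_l=\sigma_2\cdots\sigma_{l-1}\in G$. Then $\gamma_l(a_{1l})=a_{12}$, so $\sigma_{1l}=\gamma_l^{-1}\sigma_1\gamma_l$, and
\begin{equation}\label{samecolor}
  \chi_l(x)=\chi_1(x)\iff\sigma_{1l}x\in Gx.
\end{equation}

\subsection{Step two: colors agree more than half of the time}
Condition on a $B(1,j)$-orbit $O$. For a $G$-orbit $c\subseteq O$, the proportion of the $j$ strands with color $c$ has mean $p_c=|c|/|O|$. Its second moment is at most $p_c/j+\Pr(\chi_1=\chi_2=c\mid O)$, and is at least $p_c^2$. Summing over $c$ and averaging over $O$ gives
\[
  \alpha(j)\geq\EE\,\frac{|B(2,j)x|}{|B(1,j)x|}-\frac1j=\EE\,\frac{|B(1,j-1)x|}{|B(1,j)x|}-\frac1j,
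\]
where the equality holds because the two subgroups are conjugate in $B(1,j)$.

Let $j$ range over the integers in $[\delta n,(1-\delta)n]$, of which there are at least $(1-3\delta)n$. For each $x$, the product of the ratios on the right telescopes, and is at least $1/|X|$. By the inequality of arithmetic and geometric means, their average exceeds $\frac12+5\delta$. Since $\alpha$ is nondecreasing, it follows that
\[
  \alpha(j)\geq\tfrac12+4\delta\qquad\text{for all }j\geq(1-\delta)n.
\]

Put $r=\lfloor n/\sqrt{\log n}\rfloor$. The functions $\alpha$ and $\beta$ are monotone and bounded, and $r=o(n)$. So among $n,n-r,n-2r,\ldots$ there is a $j\geq(1-\delta)n$ with
\begin{equation}\label{stable}
  \alpha(j)-\alpha(j-r)=o(1),\qquad\beta(j)-\beta(j-r)=o(1).
\end{equation}
We fix this $j$ from now on, and put
\[
  F=\{r+1,\ldots,j\},\qquad G_3=B(3,j),\qquad G_F=B(F).
\]

\subsection{Step three: a majority color can survive a crossing}
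Let $\varphi(x)$ be the proportion of $l\in F$ with $\chi_l(x)=\chi_1(x)$, and let
\[
  M\coloneqq\{x:\varphi(x)\geq\tfrac12+2\delta\}.
\]
Since $\EE\varphi=\alpha(j)\geq\frac12+4\delta$, we have $\Pr(M)\geq2\delta$. By \eqref{shift}, $M$ is invariant under $B(2,r)$.

Let $\psi(x)$ be the proportion of $i\in\{2,\ldots,r\}$ with $\chi_i(x)=\chi_1(x)$. The events $\chi_l=\chi_1$ for $2\leq l\leq j$ all have the same probability, and so do their pairwise intersections. Expanding the square gives
\[
  \EE(\varphi-\psi)^2\leq\frac1{r-1}+\frac1{|F|}=o(1).
\]
Let $E=\{x\in M:\chi_2(x)=\chi_1(x)\}$. For $2\leq i\leq r$, the braid $\gamma_i$ preserves $M$ and $\chi_1$, and $\chi_2(\gamma_ix)=\chi_i(x)$. Averaging over $i$, we obtain
\[
  \Pr(E)=\EE(1_M\psi)\geq\EE(1_M\varphi)-o(1)\geq(\tfrac12+2\delta)\Pr(M)-o(1).
\]
By \eqref{shift}, both $E$ and $\sigma_1E$ are contained in $M$. Hence $E^*\coloneqq E\cap\sigma_1^{-1}E$ satisfies
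\[
  \Pr(E^*)\geq2\Pr(E)-\Pr(M)\geq8\delta^2-o(1).
\]
For $x\in E^*$, the four colors $\chi_1(x)$, $\chi_2(x)$, $\chi_1(\sigma_1x)$ and $\chi_2(\sigma_1x)$ are equal.

\subsection{Step four: a crossing can be undone by distant strands}
We show that $\sigma_1x\in G_3x$ for all $x\in E^*$ outside a set of probability $o(1)$. For $l\in F$ define
\[
  U_l\coloneqq\{x:G_3\gamma_lx=G_3x\},\qquad U_l'\coloneqq\{x:G_3\gamma_l\sigma_1x=G_3\gamma_lx\}.
\]
Since $\sigma_1$ commutes with $G_3$, the event $U_l$ implies $\chi_l=\chi_2$. Since $\gamma_l\in G$ and $G_3\leq G$, the event $U_l'$ implies $\chi_2=\chi_1$.

Both events have probability $\alpha(j-1)$. For $U_l$, substitute $y=\sigma_3\cdots\sigma_{l-1}x$ to obtain the condition $\sigma_2y\in G_3y$, and apply \eqref{coords}. The event $U_l'$ says that $\sigma_1x\in\gamma_l^{-1}G_3\gamma_lx$. The braid $\sigma_l\cdots\sigma_{j-1}$ commutes with $\sigma_1$, and conjugates this subgroup to $\gamma_j^{-1}G_3\gamma_j=B(2,j-1)$.

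By \eqref{stable}, the events $U_l$ and $U_l'$ therefore differ from the events $\chi_l=\chi_2$ and $\chi_2=\chi_1$, respectively, by sets of probability $o(1)$.

Now choose $l\in F$ uniformly and independently of $x$. If $x\in E^*$, then with probability at least $\frac12$ we have $\chi_l(x)=\chi_1(x)$. In that case strands $1$, $2$ and $l$ have the same color, both at $x$ and at $\sigma_1x$. Outside a set of pairs $(x,l)$ of probability $o(1)$, it follows that $x\in U_l$, $x\in U_l'$ and $\sigma_1x\in U_l$, so that
\[
  G_3x=G_3\gamma_lx=G_3\gamma_l\sigma_1x=G_3\sigma_1x.
\]
This proves the assertion.

By \eqref{coords} and \eqref{stable}, the event $\sigma_1x\in G_Fx$ differs from the larger event $\sigma_1x\in G_3x$ by a set of probability $o(1)$. For $2\leq i\leq r$, the braid $\gamma_i$ preserves $M$ and commutes with $G_F$. We conclude that, for large $n$,
\begin{equation}\label{window}
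  \Pr\bigl(x\in M\text{ and }\sigma_{1i}x\in G_Fx\bigr)\geq7\delta^2\qquad\text{for }2\leq i\leq r.
\end{equation}

\subsection{Step five: some strands are interchangeable}
Let $Q(x)$ be the set of $i\in\{2,\ldots,r\}$ with $\sigma_{1i}x\in G_Fx$. By \eqref{window}, the set
\[
  Y\coloneqq\{x\in M:|Q(x)|\geq\delta^2r\}
\]
has probability at least $6\delta^2-o(1)$.

Let $x\in Y$ and $Q=Q(x)$. The group $B(\{1\}\cup Q)$ commutes with $G_F$, and its generators $\sigma_{1i}$ preserve the orbit $G_Fx$. The permutation group it induces on this orbit commutes with a transitive group. It therefore acts freely, and has order at most $|X|\leq2^n$. By our choice of $r$, we have $(|Q|+1)!>2^n$ for large $n$. By Kolay's theorem \cite{Kol23}, this permutation group is cyclic. So $B(\{1\}\cup Q)'$ fixes $x$, and all arcs in $D_{\{1\}\cup Q}$ lie in a single $\sim_x$-class $\mathcal A$.

\subsection{Step six: a majority of the strands are interchangeable}
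Keep the notation of step five. We claim that $a_{1l}\in\mathcal A$ whenever $l\in F$ and $\sigma_{1l}x\in G_Fx$.

Choose distinct $i,i'\in Q$. Since $G_F$ commutes with $B(1,r)$, the relation $a_{1i}\sim_ya_{ii'}$ holds at every $y\in G_Fx$, and in particular at $y=\sigma_{1l}x$. The chords $a_{ii'}$ and $a_{1l}$ are disjoint, so $\sigma_{1l}^{-1}(a_{1i})\sim_xa_{ii'}$. By \eqref{triangle}, this says that $\sigma_{1i}(a_{1l})\in\mathcal A$. By Lemma~\ref{classes} the class $\mathcal A$ is invariant under $\sigma_{1i}^{-1}$, and the claim follows.

Since $x\in M$, at least $(\frac12+2\delta)|F|$ indices $l\in F$ satisfy $\sigma_{1l}x\in Gx$, by \eqref{samecolor}. For each $l\in F$, the probability that $\sigma_{1l}x$ lies in $Gx$ but not in $G_Fx$ is $o(1)$, by \eqref{coords} and \eqref{stable}. By Markov's inequality, with probability $1-o(1)$ this happens for only $o(n)$ indices $l$. We also have $|F|\geq(1-\delta)n-r$ and $(\frac12+2\delta)(1-\delta)>\frac12+\delta$. So, with probability at least $5\delta^2$, the point $x$ lies in $Y$ and $a_{1l}\in\mathcal A$ for at least $(\frac12+\delta)n$ indices $l\in F$.

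For $2\leq i\leq r$, let $Y_i$ be the event that $a_{1l}\sim_xa_{1i}$ for at least $(\frac12+\delta)n$ indices $l\in F$. Each point $x$ as above lies in $Y_i$ for every $i\in Q(x)$, so
\[
  \sum_{i=2}^r\Pr(Y_i)\geq5\delta^4r.
\]
The braid $\gamma_i$ carries $a_{1i}$ to $a_{12}$ and fixes $a_{1l}$ for $l\in F$, so all the $Y_i$ have the same probability. Hence $\Pr(Y_2)\geq\delta^4$. Every $x\in Y_2$ satisfies $|S(x)|\geq(\frac12+\delta)n$, which completes the proof.
\end{proof}

\end{document}
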